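\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\kk}{\mathbf k}
\newcommand{\PP}{\mathbf P}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title{Factorization of generically finite maps in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Suppose that $f:X\dashrightarrow Y$ is a dominant rational map between nonsingular projective
varieties of the same dimension $n\ge 1$, over an algebraically closed field $\kk$. One would like to
build $f$ from simple maps without leaving the class of nonsingular projective varieties.
For birational $f$ the natural building blocks are blow ups of nonsingular subvarieties. In
general finite morphisms must be added. We call a morphism of nonsingular varieties
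{\it elementary} if it is the blow up of a nonsingular subvariety, or if it is finite and
surjective (and hence flat). A {\it tower} is a product of elementary morphisms.

In characteristic zero, every birational map is a product of blow ups and blow downs with
nonsingular centers. This is the weak factorization theorem of \cite{AKMW} and \cite{W}. These
proofs do not bound the number of changes of direction in terms of $n$. The strong factorization
conjecture predicts that one change suffices. For 3-folds, Cutkosky \cite{C1}, \cite{C2} reduced the
conjecture to the toroidal case by proving toroidalization, and Tschinkel and Zhang \cite{TZ}
recently settled that case. Adiprasito and Pak \cite{AP} proved a weighted form of the toric
conjecture in all dimensions.

Much less is known in positive characteristic. Toroidalization is false there, as is pointed out
in \cite{C1}, and it fails even along a valuation \cite{C3}. The usual first step towards a
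factorization is Hironaka's principalization of ideals by blow ups of nonsingular centers \cite{H}.
In positive characteristic this is known in dimension at most three (\cite{Ab}, \cite{CP}), and it
is open in general. The alterations of de Jong \cite{dJ1} exist in every dimension, but they do
not come with a decomposition into elementary morphisms.

We prove that factorization into elementary morphisms is possible in every dimension and every
characteristic, and that the number of changes of direction can be bounded linearly in the dimension.

\begin{Theorem}\label{TheoremA}
Suppose that $f:X\dashrightarrow Y$ is a dominant rational map of nonsingular projective
varieties of dimension $n$, over an algebraically closed field $\kk$ of arbitrary characteristic.
Let $\Omega$ be an algebraic closure of $\kk(X)$, and regard $\kk(Y)$ as a subfield of $\kk(X)$ by
means of $f$. Then there exists a diagram of nonsingular projective varieties
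$$
\begin{array}{ccccccccccccc}
&&Z_1&&&&Z_2&&&&Z_m&&\\
&\swarrow&&\searrow&&\swarrow&&\searrow&\cdots&\swarrow&&\searrow&\\
X&&&&X_1&&&&&&&&Y
\end{array}
$$
with $m\le 4n+2$, such that all of the function fields are subfields of $\Omega$, and each arrow
is a tower which induces the inclusion of function fields.
\end{Theorem}

The proof depends on the following theorem, which says that over projective space
de Jong's alteration can be chosen to be a tower.

\begin{Theorem}\label{TheoremB}
Suppose that $V\rightarrow \PP^n$ is a dominant, generically finite morphism of projective varieties
over $\kk$, and that $Z\subset V$ is a proper closed subset. Then there exists a tower
$T\rightarrow\PP^n$ which factors through $V$, such that the preimage of $Z$ in $T$ is contained in
a simple normal crossings divisor. The tower consists of at most $n$ finite morphisms and of blow
ups of nonsingular subvarieties of codimension two.
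\end{Theorem}

Taking $V$ to be the blow up of an ideal, we obtain a principalization theorem in which finite
morphisms are allowed along with blow ups.

\begin{Corollary}\label{CorC}
Suppose that $\mathcal I$ is a nonzero ideal sheaf on a nonsingular variety $X$ over $\kk$. Then
every point of $X$ has a Zariski open neighborhood $U$ with a tower $T\rightarrow U$ such that
$\mathcal I\OO_T$ is the ideal of a divisor whose support has simple normal crossings. If
$X=\PP^n$, we can take $U=X$.
\end{Corollary}

These results fall short of the classical conjectures. They prove neither strong factorization in
dimension four or more, nor weak factorization or resolution of singularities in positive
characteristic. Even if $f$ is birational, finite morphisms of degree greater than one occur in
Theorem \ref{TheoremA}, and the intermediate function fields need not contain $\kk(Y)$. We do not
know if one can take $U=X$ in Corollary \ref{CorC} for every nonsingular projective $X$.

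The proofs combine several known ideas. Induction on dimension through families of nodal
curves is the method of de Jong \cite{dJ1}, \cite{dJ2}. Its combination with toroidal
geometry, and the use of a fibration by projective lines, come from the characteristic zero
proofs of weak resolution by Abramovich and de Jong \cite{AdJ} and by Bogomolov and Pantev \cite{BP}.
Finite morphisms between nodal models of curves were studied over a discrete valuation ring by
Liu \cite{L}, among others. Our nonsingular finite covers play the role of Kawamata's covers
\cite{Ka}, and they are constructed by the slicing argument of Kresch and Vistoli \cite{KV}. The
bound on $m$ uses the theorem of Adiprasito and Pak.

\section{An outline of the proof}

A nonsingular projective variety is finite over $\PP^n$, and so is $(\PP^1)^n$. Thus it suffices
to connect the copies of $(\PP^1)^n$ which are defined by two transcendence bases of $\Omega$. We
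exchange the elements of the bases one at a time. Suppose that $x$ is exchanged for $y$, and let $F$
be the algebraic closure of the field generated by the other $n-1$ elements. Then $x$ and $y$ are
rational functions on a curve $\Gamma$ over $F$.

\vskip .1truein
\noindent{\bf Step 1.} (Theorem \ref{TheoremKey}) Over a sufficiently large nonsingular base $B$, we
extend $x$ to a finite morphism from a family of nodal curves $C$, with geometric generic fiber
$\Gamma$, to a family of nodal curves of genus zero. The second family has a resolution $P$ which is
obtained from $B\times\PP^1$ by blowing up nonsingular centers. The normalization $C^*$ of $P$ in
$\kk(C)$ has simplicial toric singularities.

The morphism $C^*\rightarrow P$ may be wildly ramified, and it need not be toroidal. We never
analyze its ramification. We only use that it pulls back monomials to monomials times units.

\vskip .1truein
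\noindent{\bf Step 2.} (Lemmas \ref{LemmaCover} and \ref{LemmaLift}) A simplicial toroidal variety
has a nonsingular finite cover, even when the characteristic divides the orders of the local class
groups. Every sequence of star subdivisions lifts to a tower over this cover. Steps 1 and 2 give
Theorem \ref{TheoremB} by induction on $n$. In particular, $B$ can be taken to be a tower over
$(\PP^1)^{n-1}$.

\vskip .1truein
\noindent{\bf Step 3.} (Theorem \ref{TheoremCompare}) The functions $x$ and $y$ lead to different
families $C$ and $C'$. We add sections to both until they become the same stable family. Each
addition is toroidal with respect to the sections already added. The remaining comparison is
combinatorial, and Step 2 turns it into a pair of towers.

\vskip .1truein
Each exchange contributes four of the varieties $Z_i$. The proof of Theorem \ref{TheoremA} is
completed in Section \ref{SecFact}.

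\section{Notation}

The field $\kk$ is algebraically closed, of arbitrary characteristic. Varieties are integral and
quasi-projective over $\kk$. Points are closed points, and fibers are fibers over closed points,
unless they are called generic. We write SNC for simple normal crossings. Preimages of divisors
are given their reduced structure.

Suppose that $F$ is an algebraically closed field of finite transcendence degree over $\kk$. A
{\it model} of $F$ is a normal projective variety $V$ together with an embedding $\kk(V)\subset F$,
such that $F$ is algebraic over $\kk(V)$. A model $V'$ {\it dominates} $V$ if
$\kk(V)\subset\kk(V')$ and this inclusion is induced by a morphism. A normal projective variety
which is dominant and generically finite over a model becomes a dominating model after a choice of
embedding. We make such choices without comment. If $x_1,\ldots,x_r$ is a transcendence basis of $F$,
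then $Q(x_1,\ldots,x_r)$ is the model $(\PP^1)^r$ with these coordinates.

A {\it base} of $F$ is a pair $(B,\Delta)$, where $B$ is a nonsingular model of $F$ and $\Delta$ is
a (possibly empty) SNC divisor on $B$. We write $\Delta_i$ for the components of $\Delta$, $t_i$ for
their local equations, and $t^a=\prod t_i^{a_i}$. A statement about bases holds {\it eventually} if
there are a model $S$ and a proper closed subset $S_0\subset S$ such that it holds whenever $B$
dominates $S$ and $\Delta$ contains the preimage of $S_0$. If finitely many statements hold
eventually, then so does their conjunction. By Theorem 4.1 of \cite{dJ1}, a statement which
holds eventually holds for some base.

\section{Finite covers of toroidal varieties}

\begin{Definition}
A {\bf toroidal variety} is a normal projective variety $V$ with a reduced divisor
$D=D_1+\cdots+D_r$, called the boundary, which has the following property. For each $p\in V$, the ring
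$\hat\OO_{V,p}$ is isomorphic to the complete local ring of a toric variety at a point $p'$, in such a way
that the components $D_i$ through $p$ correspond bijectively to the invariant prime divisors
through $p'$.
\end{Definition}

These are the projective toroidal embeddings without self intersection of Chapter II of
\cite{KKMS}, whose theory is valid in every characteristic. We recall what we need. There is a
cone complex $\Sigma(V)$, whose rays correspond to the $D_i$. We write $v_i$ for their primitive
vectors. A {\it toroidal modification} of $V$ is a projective birational morphism
$V'\rightarrow V$, with $V'$ normal, which is toric over each $\hat\OO_{V,p}$. It is determined by a
subdivision of $\Sigma(V)$, and $V'$ is toroidal with boundary the preimage of $D$.

We call $V$ {\it simplicial} if all of its cones are simplicial. The $D_i$ are then
$\mathbf Q$-Cartier. Suppose that $V$ is simplicial, $\tau$ is a cone with rays $v_i$ for $i\in I$,
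and the $b_i$ are positive integers. Let $V_\tau$ be the connected component of
$\bigcap_{i\in I}D_i$ which corresponds to $\tau$, and let $b$ be sufficiently divisible. The
{\it star subdivision} at $\sum b_iv_i$ is the normalized blow up of the ideal $\mathcal J$ which is
trivial away from $V_\tau$, and is given near $V_\tau$ by
\begin{equation}\label{eqJ}
\mathcal J=\sum_{i\in I}\OO_V\left(-\tfrac{b}{b_i}D_i\right).
\end{equation}
We use two standard facts.
\begin{enumerate}
\item[(T1)] A simplicial toroidal variety can be made nonsingular by a sequence of star
subdivisions (\cite{KKMS}).
\item[(T2)] Suppose that $V$ and $U'$ are toroidal modifications of $U$, and that $V$ is nonsingular.
Then a sequence of blow ups of codimension two strata transforms $V$ into a nonsingular toroidal
modification of $U'$ (\cite{DP}, applied to one cone of $\Sigma(V)$ after another).
\end{enumerate}

\begin{Lemma}\label{LemmaAP}
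Suppose that $V$ and $V'$ are nonsingular toroidal modifications of the same toroidal variety. Then
there exists a nonsingular toroidal variety $W$ which is obtained from each of them by a sequence of
star subdivisions.
\end{Lemma}

\begin{proof}
Theorem 1.1 of \cite{AP} states that two triangulations of a geometric complex in $\mathbf R^N$ have
a common iterated stellar subdivision, whose vertices can be taken to be rational if the given
vertices are rational.

After a barycentric subdivision, $\Sigma(V)$ is the cone over a simplicial complex. It embeds in
some $\mathbf R^N$, linearly on each cone, by sending the $v_i$ to the standard basis vectors. By
(T2) we may assume that $\Sigma(V')$ subdivides $\Sigma(V)$. Intersecting with the hyperplane on
which the coordinates sum to $1$, we obtain two rational triangulations of the same complex. We apply
the theorem just quoted, and then (T1).
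\end{proof}

\begin{Definition}
Suppose that $V$ is a simplicial toroidal variety. An {\bf adapted cover} of $V$ is a finite
surjective morphism $\pi:T\rightarrow V$ from a nonsingular variety, such that $\pi^{-1}(D)$ is a SNC
divisor and each $\pi^{-1}(D_i)$ is nonsingular (but possibly disconnected).
\end{Definition}

The next proof follows the argument of \cite{KV}. We give it in full, since the stabilizers which
are implicit in it may be nonreduced.

\begin{Lemma}\label{LemmaCover}
Suppose that $V$ is a simplicial toroidal variety and $m_1,\ldots,m_r$ are positive integers. Then
there exists an adapted cover $\pi:T\rightarrow V$ such that $\pi^*D_i=m_i\,\pi^{-1}(D_i)$ for all $i$.
\end{Lemma}

\begin{proof}
Let $n=\dim V$. Choose $c>0$ such that all $\frac c{m_i}D_i$ are Cartier divisors. For
$a\in\ZZ^r$ set
$$
\LL_a=\OO_V\Bigl(\sum_i\lfloor a_i/m_i\rfloor D_i\Bigr),
\qquad\text{and let}\qquad
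\mathcal C=\bigoplus_{a\in\ZZ^r}\LL_a .
$$
Let $e_1,\ldots,e_r$ be the standard basis of $\ZZ^r$, and let $g_i$ be a local generator of the
invertible sheaf $\LL_{ce_i}$. Then $\LL_{a+ce_i}=g_i\LL_a$, so $\mathcal C$ is an $\OO_V$-algebra of
finite type. Let $y_i\in\mathcal C$ be the section $1$ of $\LL_{e_i}$. Up to a unit of $\mathcal C$,
$y_i^c$ is a local equation of $\frac c{m_i}D_i$.

We claim that $\operatorname{Spec}\mathcal C$ is nonsingular, and that the divisors $y_i=0$ are
nonsingular and cross normally. This can be checked over $\hat\OO_{V,p}$, so we may assume that $V$ is
an affine toric variety with character lattice $M$ and rays $v_1,\ldots,v_s$, and that $D_i$ is empty
for $i>s$. Then $\mathcal C$ is the algebra of the monoid
$$
\{(u,a)\in M\times\ZZ^r\mid m_i\langle u,v_i\rangle+a_i\ge0\text{ for }1\le i\le s\}
\cong M\times\mathbf N^s\times\ZZ^{r-s},
$$
and $y_1,\ldots,y_s$ are the generators of $\mathbf N^s$. The claim follows.

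Take variables $z_{ij}$ for $0\le i\le r$ and $0\le j\le n$. For a monomial $z^\alpha$, let
$a(\alpha)\in\ZZ^r$ have the entries $\sum_j\alpha_{ij}$, for $1\le i\le r$. Set
$$
\mathcal A=\bigoplus_\alpha\LL_{a(\alpha)}z^\alpha,\qquad R=\operatorname{Proj}_V\mathcal A,
$$
where $\mathcal A$ is graded by the total degree in $z$. Put $g_0=1$. Locally, $\mathcal A$ is a
finite module over the polynomial ring $\OO_V[g_iz_{ij}^c]$, and these subrings patch. Thus $R$ is
finite and surjective over a $\PP^d$-bundle on $V$, where $d=(r+1)(n+1)-1$. In particular, $R$ is a
projective variety of dimension $n+d$, and its fibers over $V$ have dimension $d$.

Let $R_i\subset R$ be the locus $g_iz_{i0}^c=\cdots=g_iz_{in}^c=0$. It has dimension $d-1$. The
complement $R^\circ$ of $R_0\cup\cdots\cup R_r$ is covered by the open sets on which
$g_iz_{ij_i}^c\ne0$ for $0\le i\le r$, for the various choices of $j_0,\ldots,j_r$. The coordinate
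ring of such an open set is the polynomial ring in the $z_{ij}/z_{ij_i}$ with $j\ne j_i$ over
$$
\bigoplus_{a\in\ZZ^r}\LL_a\prod_{i=1}^r(z_{ij_i}/z_{0j_0})^{a_i}\cong\mathcal C .
$$
By the claim, $R^\circ$ is nonsingular, and $D_i$ pulls back to $m_iY_i$, where the $Y_i$ are
nonsingular divisors on $R^\circ$ which cross normally.

Embed $R$ in a projective space, and intersect it with $d$ general hypersurfaces of degree $e>n$.
The intersection $T'$ has pure dimension $n$ and is disjoint from all $R_i$. By Bertini's theorem for
very ample linear systems, $T'$ is nonsingular and transversal to all intersections of the $Y_i$.

Containing a given irreducible subvariety of positive dimension imposes at least $e+1$ conditions on
a hypersurface of degree $e$. As $\dim V<e+1$, each of our general hypersurfaces contains no positive
dimensional component of any fiber over $V$ of the preceding intersection. Thus each of them lowers
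the maximal fiber dimension by one, and $T'\rightarrow V$ is finite. Any connected component $T$ of $T'$
has the required properties.
\end{proof}

\begin{Lemma}\label{LemmaLift}
Suppose that $V$ is a simplicial toroidal variety, $\pi:T\rightarrow V$ is an adapted cover, and $V'$
is obtained from $V$ by a sequence of star subdivisions. Then there exists a commutative diagram
$$
\begin{array}{ccc}
T'&\rightarrow&V'\\
\downarrow&&\downarrow\\
T&\rightarrow&V
\end{array}
$$
such that $T'\rightarrow T$ is a tower and $T'\rightarrow V'$ is an adapted cover.
\end{Lemma}

\begin{proof}
It suffices to treat a single star subdivision, given by an ideal (\ref{eqJ}) with $|I|\ge2$. Let
$E_i=\pi^{-1}(D_i)$. Since $\pi$ is finite, distinct $E_i$ have no common component. We apply Lemma
\ref{LemmaCover} to $T$, with boundary $\sum E_i$ and a suitable multiplier for each component, and
replace $T$ with the resulting cover. We may thus assume that $\pi^*D_i=lb_iE_i$ for all $i\in I$,
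with a positive integer $l$ which is independent of $i$.

The set $\pi^{-1}(V_\tau)$ is a union of connected components of $\bigcap_{i\in I}E_i$, so it is
nonsingular. Let $T'\rightarrow T$ be its blow up. Near this set, $\mathcal J\OO_T$ is generated by
the $lb$-th powers of local equations of the $E_i$ for $i\in I$. Hence $T'$ is the normalized blow up
of $\mathcal J\OO_T$, and it is therefore finite over the normalized blow up $V'$ of $\mathcal J$.
The preimage of $D$ in $T'$ is a SNC divisor. Its exceptional components map onto the exceptional
divisor of $V'$, and the components of the strict transform of $E_i$ map onto the strict transform of
$D_i$. Thus $T'\rightarrow V'$ is adapted.
\end{proof}

\section{Prepared families of curves}

In this section and the next, $F$ is an algebraically closed field of finite transcendence degree
over $\kk$, and all bases are bases of $F$. Suppose that $L$ is the function field of a nonsingular
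projective curve $\Gamma$ over $F$.

\begin{Definition}
A {\bf family} for $L$ is a flat projective morphism $C\rightarrow S$ to a model of $F$, whose fibers
are connected nodal curves, together with an identification $C\times_S\operatorname{Spec}F=\Gamma$ and
a finite (possibly empty) set of pairwise disjoint sections in the smooth locus. These sections are
called the {\bf marks}.
\end{Definition}

A family is a normal variety, so it is a model of the algebraic closure of $L$. If $B$ dominates $S$,
we write $C_B$ for the family $C\times_SB$. At a node of a fiber we have
$\hat\OO_C=\hat\OO_S[[u,v]]/(uv-h)$, where $h\ne0$ is called the {\it thickness} of the node. We use
three known results.
\begin{enumerate}
\item[(F1)] Every $\kk$-morphism from $\Gamma$ to a projective variety extends to some family for $L$
(Theorem 2.4 of \cite{dJ2}; see also Theorem 1.5 of \cite{T}).
\item[(F2)] An isomorphism between the generic fibers of two stable pointed curves over a normal
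integral scheme extends uniquely to an isomorphism of the curves, since the scheme of isomorphisms is
finite over the base (\cite{DM}, \cite{Kn}).
\item[(F3)] Suppose that $s$ is a section of a family $C$ which is not a mark. Then there is a family
$C^s\rightarrow C$, whose marks are the lifts of $s$ and of the marks of $C$. It is obtained by
inserting a projective line with three special points wherever $s$ meets a node or a mark
(Theorem 2.4 of \cite{Kn}; the construction is local and does not require $C$ to be stable). If $s$
passes through a node and has the equations $u=\alpha$, $v=\beta$, then $C^s$ is formally the blow up
of $(u,\alpha)$. If $s$ meets the mark $z=0$ and has the equation $z=\gamma$, then $C^s$ is the blow
up of $(z,\gamma)$.
\end{enumerate}

We call a finite set $M\subset\Gamma(F)$ {\it sufficient} for $C$ if its points extend to sections of
$C$, these sections include the marks, and every component of every fiber meets three of them in
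distinct nonsingular points of the fiber. In this case, adding the sections of $M$ one at a time by
(F3) produces a stable family $C^M\rightarrow C$.

\begin{Lemma}\label{LemmaSections}
Suppose that $C$ is a family for $L$. Then there exists a finite set $M_0\subset\Gamma(F)$ such that
for every finite set $M\supset M_0$ the following holds eventually: $M$ is sufficient for $C_B$, and
over $B-\Delta$ the family $C_B$ is smooth and the sections of $M$ are pairwise disjoint.
\end{Lemma}

\begin{proof}
Embed $C$ in a projective space. If $q\in S$, then a general cubic hypersurface meets the fiber over
$q$ transversally, in nonsingular points. Its intersection $H$ with $C$ is finite and \'etale over a
neighborhood of $q$. Over this neighborhood, $H$ meets every component of every fiber in at least
three nonsingular points. Finitely many such neighborhoods cover $S$. Let $M_0$ consist of the marks
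and of the points of $\Gamma$ on the corresponding $H$.

A point of $\Gamma(F)$ gives a morphism $\operatorname{Spec}F\rightarrow C$, which eventually extends
to $B$. Over the preimage of one of our neighborhoods, $H\times_SB$ is then a finite \'etale cover of a
normal variety with split generic fiber. It is thus a disjoint union of sections from $M_0$, and $M$ is
sufficient. The other two conditions hold over a dense open set, so they hold eventually.
\end{proof}

\begin{Definition}
A family $C\rightarrow B$ over a base $(B,\Delta)$ is {\bf prepared} if it is smooth over $B-\Delta$,
and $C$ is a toroidal variety whose boundary is the union of the marks and the preimage of $\Delta$.
\end{Definition}

Suppose that $C$ is smooth over $B-\Delta$. Then every node has a formal equation
\begin{equation}\label{eqNode}
uv=t^a .
\end{equation}
The branches of the boundary at this node are $t_i=0$ if $a_i=0$, and $u=t_i=0$ and $v=t_i=0$ if
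$a_i>0$. Thus $C$ is prepared exactly when the last two branches never lie on the same component. In
particular, the condition does not depend on the marks.

\begin{Lemma}\label{LemmaPrepared}
Suppose that all components of all fibers of a family $C$ are nonsingular. Then $C_B$ is eventually
prepared.
\end{Lemma}

\begin{proof}
We may assume that the conclusions of Lemma \ref{LemmaSections} hold. Suppose that a component $D$ of
the preimage of $\Delta_i$ contains both of the branches $u=t_i=0$ and $v=t_i=0$ at some node. Then the
general fiber of $D\rightarrow\Delta_i$ is singular. Some section meets $D$ at a point where
$C_B\rightarrow B$ is smooth, and so it maps $\Delta_i$ into $D$. The generic fiber of
$D\rightarrow\Delta_i$ is thus irreducible with a smooth rational point, so it is geometrically
irreducible. Hence the general fiber of $D\rightarrow\Delta_i$ is a singular component of a fiber of
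$C$, which is a contradiction.
\end{proof}

The following lemma is essentially Proposition 3.6 of \cite{dJ1}.

\begin{Lemma}\label{LemmaResolve}
Suppose that $C\rightarrow B$ is prepared. Then $C$ has a nonsingular toroidal modification which is a
family over $B$ and is an isomorphism away from the nodes.
\end{Lemma}

\begin{proof}
Let $D$ be a component of the preimage of $\Delta_i$. The ideal of $D$ is invertible except at the
nodes (\ref{eqNode}) on $D$ with $a_i>0$ and $|a|=\sum a_j\ge2$. At such a node it is $(u,t_i)$ or
$(v,t_i)$. The blow up of $D$ replaces this node with a projective line which contains two nodes, of
thickness $t_i$ and $t^a/t_i$. It is a toroidal modification, and it is again a prepared family.
If the maximum of $|a|$ over all nodes is at least $2$, then we lower it by blowing up, in turn, the
strict transforms of all components of the preimage of $\Delta$. When $|a|=1$ at all nodes, the
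family is nonsingular.
\end{proof}

\begin{Theorem}\label{TheoremCompare}
Suppose that $C$ and $C'$ are families for $L$ whose fibers have nonsingular components. Then the
following holds eventually. The families $C_B$ and $C'_B$ are prepared, and for any nonsingular
toroidal modifications $V$ of $C_B$ and $V'$ of $C'_B$ there is a diagram of nonsingular models
$$
V\leftarrow T\rightarrow W\leftarrow T'\rightarrow V'
$$
in which the outer arrows are towers and the inner arrows are finite.
\end{Theorem}

\begin{proof}
Choose a finite set $M$ which contains the sets of Lemma \ref{LemmaSections} for both families.
Eventually the conclusions of Lemmas \ref{LemmaSections} and \ref{LemmaPrepared} hold for both, and
$\kk(C_B)=\kk(C'_B)$. By (F2) we then have $(C_B)^M=(C'_B)^M$. Let
$$
(C_B)^M=C_l\rightarrow\cdots\rightarrow C_1\rightarrow C_0=C_B
$$
be the sequence obtained by adding the sections one at a time. In (F3), the function $\alpha$ divides the
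thickness $t^a$, and $\gamma$ vanishes only on $\Delta$. Both are therefore monomials in the $t_i$, up to
units. By induction, $C_{j+1}\rightarrow C_j$ is a toroidal modification, where the new mark is not
counted in the boundary, and $C_{j+1}$ is prepared.

Set $V_0=V$, and suppose that $V_j$ is a nonsingular toroidal modification of $C_j$. By (T2) there is a
product of blow ups of nonsingular centers $V_{j+1}\rightarrow V_j$ such that $V_{j+1}$ is a toroidal
modification of $C_{j+1}$, again with the new mark omitted from the boundary. At a point of the new
mark, $C_{j+1}$ is formally $B\times\mathbf A^1$ and the mark is $B\times\{0\}$. The modification is
given there by monomials in the $t_i$ alone. Hence it remains toroidal when the new mark is added to
the boundary.

We obtain in this way a tower $V_l\rightarrow V$ such that $V_l$ is a nonsingular toroidal modification of
$(C_B)^M$. The same construction applied to $V'$ gives a second one, $V'_{l'}$. By Lemma \ref{LemmaAP}
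there is a nonsingular $W$ which is obtained from both by star subdivisions. We now apply Lemma
\ref{LemmaLift} to the identity covers of $V_l$ and $V'_{l'}$.
\end{proof}

\section{Finite morphisms of families}

The first lemma is known (see Section 4 of \cite{dJ2}). We include its short proof, which makes no
assumption on the order of the group.

\begin{Lemma}\label{LemmaQuotient}
Suppose that $C\rightarrow B$ is a family over a nonsingular model, and $G$ is a finite group of
automorphisms of $C$ over $B$ which permutes the marks. Suppose that the two branches at each node lie
on components of the fiber which are not conjugate under $G$. Then $C/G\rightarrow B$ is a family, whose
marks are the images of the marks of $C$, and whose fibers have nonsingular components. A point of $C$
is a node if and only if its image is a node.
\end{Lemma}

\begin{proof}
Let $p\in C$ have stabilizer $G_p$ of order $e$. Set $A=\hat\OO_{C,p}$, and let $R$ be the complete
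local ring of $B$ at the image of $p$. The group $G_p$ acts faithfully on the domain $A$, and
$A^{G_p}$ is the complete local ring of $C/G$ at the image of $p$.

Suppose that $A=R[[u]]$, and let $U=\prod_{g\in G_p}g(u)$. By Weierstrass preparation, $A$ is free of
rank $e$ over the normal ring $R[[U]]\subset A^{G_p}$. Hence $A^{G_p}=R[[U]]$.

Suppose that $A=R[[u,v]]/(uv-h)$, and let $U=\prod g(u)$ and $U'=\prod g(v)$, so that $UU'=h^e$. Since
$G_p$ preserves the branches, the images of $U$ and $U'$ in $\kk[[u,v]]/(uv)$ are units times $u^e$ and
$v^e$. Thus $A$ is free of rank $2e$ over $R[[U+U']]$. The normal domain
$A'=R[[U,U']]/(UU'-h^e)$ is free of rank $2$ over the same ring. It follows that $A'\rightarrow A$ is
finite and injective, of degree $e$. Hence $A^{G_p}=A'$.

This shows that $C/G$ is flat over $B$ with nodal fibers, and it identifies the nodes. By our hypothesis,
the two branches at a node of $C/G$ lie on different components. If the images of two marks meet, then
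these marks are conjugate, so their images coincide.
\end{proof}

The next lemma is a special case of Danilov's theorem on birational morphisms with one dimensional
fibers \cite{D}. We give a direct proof.

\begin{Lemma}\label{LemmaGenus0}
Suppose that $P\rightarrow B$ is a family with $P$ and $B$ nonsingular, and that
$\phi:P\rightarrow B\times\PP^1$ is a birational morphism over $B$. Then $\phi$ is a product of blow ups
of nonsingular subvarieties of codimension two.
\end{Lemma}

\begin{proof}
Each fiber of $P$ is a tree of projective lines. Exactly one of its components, the root, is not
contracted by $\phi$. Call a component a leaf if it is not the root and it contains exactly one node. If
there are no leaves, then $\phi$ is an isomorphism.

Otherwise, let $\mathcal H$ be an ample line bundle on $P$, and let $d$ be the least degree of
$\mathcal H$ on a leaf. The sheaf $\omega_{P/B}$ has degree $-1$ on the leaves, degree at least $-2$ on
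the roots, and nonnegative degree on all other components. Thus
$$
\mathcal M=\mathcal H\otimes\omega_{P/B}^{\otimes d}\otimes\phi^*\OO_{\PP^1}(2d)
$$
has degree zero on the leaves of $\mathcal H$-degree $d$, and positive degree on all other components. On
each fiber, the powers of $\mathcal M$ are globally generated and have vanishing $H^1$. So the relative
section algebra of $\mathcal M$ is flat over $B$ and commutes with base change. It defines a morphism
$\psi:P\rightarrow P_1$ to a family, which contracts these leaves to nonsingular points of the fibers
and is an isomorphism elsewhere. Hence $P_1$ is nonsingular, and $\phi$ factors through $P_1$.

We examine $\psi$ over a complete local ring of $B$. Choose disjoint sections in the smooth locus of $P$,
two through each contracted leaf and three through each other component of the closed fiber. They make
$P$ stable. Their images in $P_1$ are disjoint, except that the two sections from a contracted leaf
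meet, with equations $z=0$ and $z=\gamma$. By (F3), blowing up these ideals $(z,\gamma)$ gives a stable
curve, and by (F2) this curve is $P$. The node on the leaf has thickness $\gamma$. Since $P$ is
nonsingular, $\gamma$ is a regular parameter on $B$. Thus the fundamental locus of $\psi$ is nonsingular
of codimension two, and $\psi$ is its blow up. The lemma follows by induction on the number of
exceptional divisors of $\phi$.
\end{proof}

\begin{Theorem}\label{TheoremKey}
Suppose that $x\in L-F$, that $V$ is a model of the algebraic closure of $L$ with $\kk(V)\subset L$,
and that $Z\subset V$ is a proper closed subset. Then there exists a family $C$ for $L$ which dominates
$V$ and whose fibers have nonsingular components, such that the following holds eventually.
\begin{enumerate}
\item[1.] $C_B$ is prepared, and its boundary contains the preimage of $Z$.
\item[2.] There are a simplicial toroidal modification $C^*$ of $C_B$ and morphisms of models
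$$
C^*\rightarrow P\rightarrow B\times\PP^1\rightarrow B\times\PP^1,
$$
where the last $\PP^1$ has the coordinate $x$. The first and third morphisms are finite, and the second
is a product of blow ups of nonsingular subvarieties of codimension two.
\end{enumerate}
\end{Theorem}

\begin{proof}
Write $x=x_0^q$, where $q$ is $1$ or a power of the characteristic, $x_0\in L$, and $L$ is separable
over $F(x_0)$. The third morphism in 2 will be given by $x=x_0^q$. Let $\tilde L$ be the Galois closure
of $L$ over $F(x_0)$, and let $\tilde\Gamma$ be its curve. Let $G$ be the Galois group, and let
$H\subset G$ be the subgroup which fixes $L$.

\vskip .1truein
\noindent{\bf Step 1.} We construct a family for $\tilde L$ to which Lemma \ref{LemmaQuotient} applies.
The inclusions of $\kk(V)$ and $\kk(x_0)$ in $\tilde L$ give a morphism
$\tilde\Gamma\rightarrow V\times\PP^1$. By (F1) it extends to a family $C_0$, which we take without
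marks. The preimage of $Z$ in $\tilde\Gamma$ is finite. By Lemma \ref{LemmaSections}, there are a finite
$G$-stable set $M$ containing this preimage and a base $(B_1,\Delta_1)$, such that $M$ is sufficient
for $(C_0)_{B_1}$, the action of $G$ is defined over $\kk(B_1)$, and the stable family
$C_1=((C_0)_{B_1})^M$ is smooth over $B_1-\Delta_1$. By (F2), $G$ acts on $C_1$.

We replace $B_1$ with the cover given by Lemma \ref{LemmaCover} with all $m_i=2$. Every node of $C_1$
now has an equation $uv=t^{2a}$. Let $C_2$ be the normalized blow up of the first Fitting ideal of
$\Omega_{C_1/B_1}$, which is $(u,v)$ at such a node and is trivial elsewhere. On the chart where $u$
divides $v$, the normalization adjoins $w=t^a/u$, and we obtain the equation $uw=t^a$. Thus $C_2$ is a
family, in which each node of $C_1$ has been replaced with a projective line containing two nodes. The
group $G$ acts on $C_2$. Each node of $C_2$ joins a component which is contracted in $C_1$ to one which
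is not, and these cannot be conjugate.

\vskip .1truein
\noindent{\bf Step 2.} By Lemma \ref{LemmaQuotient}, $C=C_2/H$ is a family for $L$ and $N=C_2/G$ is a
family for $F(x_0)$. Their fibers have nonsingular components. We forget the marks of $N$. The morphism
$C\rightarrow N$ is finite, and a point of $C$ is a node exactly when its image is a node. These
properties are preserved by base change. The morphisms from $C_2$ to $V$ and to $\PP^1$ descend to
$C\rightarrow V$ and to a birational morphism $N\rightarrow B_1\times\PP^1$.

On the generic fiber of $C$, the preimage of $Z$ lies in the marks. Thus, by Lemma \ref{LemmaPrepared},
statement 1 holds eventually, and $N_B$ is eventually prepared. Let $P\rightarrow N_B$ be the
resolution of Lemma \ref{LemmaResolve}. By Lemma \ref{LemmaGenus0}, $P\rightarrow B\times\PP^1$ is a
product of blow ups of nonsingular subvarieties of codimension two. Let $C^*$ be the normalization of $P$
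in $\kk(C_B)$. It is finite over $P$, and it is projective and birational over $C_B$.

\vskip .1truein
\noindent{\bf Step 3.} It remains to show that $C^*$ is a simplicial toroidal modification of $C_B$. Away
from the nodes, $C_B$ is nonsingular and $C^*\rightarrow C_B$ is an isomorphism. Suppose that a node
$uv=t^a$ of $C_B$ lies over the node $u'v'=t^{a'}$ of $N_B$. In the complete local ring of $C_B$, the
divisors of $u'$ and $v'$ are supported on the boundary. Hence each of $u'$ and $v'$ is a unit times a
monomial of the form $u^it^b$ or $v^it^b$. By finiteness, $u'$ and $v'$ generate an ideal of
$\kk[[u,v]]/(uv)$ which is primary for the maximal ideal. Since $u'v'$ is a monomial in the $t_i$, it
follows, after possibly interchanging $u$ and $v$, that
\begin{equation}\label{eqUnits}
u'=\epsilon_1u^e,\qquad v'=\epsilon_2v^e,\qquad a'=ea
\end{equation}
for some $e>0$ and units $\epsilon_1,\epsilon_2$.

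The cones of the two nodes are
$$
\sigma=\{(\tau,\xi)\mid\tau\ge0,\ 0\le\xi\le\langle a,\tau\rangle\},\qquad
\sigma'=\{(\tau,\xi')\mid\tau\ge0,\ 0\le\xi'\le e\langle a,\tau\rangle\}.
$$
By (\ref{eqUnits}), pulling back monomials corresponds to the linear isomorphism
$\sigma\rightarrow\sigma'$ given by $\xi'=e\xi$. Over the node of $N_B$, the variety $P$ is the
normalized blow up of a monomial ideal, which defines a subdivision of $\sigma'$ into nonsingular cones.
The pullback of this ideal to $C_B$ is again a monomial ideal, as the units do not affect it, and $C^*$ is
its normalized blow up. Thus $C^*$ is the toric modification given by the preimage of that subdivision in
$\sigma$. All cones of this preimage are simplicial.
\end{proof}

\section{Towers over projective space}

\begin{Theorem}\label{TheoremTower}
Suppose that $x_1,\ldots,x_n$ is a transcendence basis of an algebraically closed field $\Omega$ over
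$\kk$, with $n\ge1$. Suppose that $V$ is a model of $\Omega$ and $Z\subset V$ is a proper closed subset. Then there
exists a tower of models $T\rightarrow Q(x_1,\ldots,x_n)$ such that
\begin{enumerate}
\item[1.] $T$ dominates $V$, and the preimage of $Z$ is contained in a SNC divisor.
\item[2.] The tower begins and ends with a finite morphism, it contains at most $n$ finite morphisms, and
the centers of its blow ups have codimension two.
\end{enumerate}
In particular, a statement about bases of $\Omega$ which holds eventually holds for some base
$(B,\Delta)$ such that $B$ is a tower of this form.
\end{Theorem}

\begin{proof}
If $n=1$, we take $T$ to be the nonsingular projective curve with function field $\kk(V)(x_1)$. Suppose
that $n\ge2$. Let $F$ be the algebraic closure of $\kk(x_1,\ldots,x_{n-1})$ in $\Omega$, and let $L$ be
the field generated by $F$, $x_n$ and $\kk(V)$. We apply Theorem \ref{TheoremKey} with $x=x_n$. By
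induction, its conclusions hold for a base $(B,\Delta)$ of $F$ such that
$B\rightarrow Q(x_1,\ldots,x_{n-1})$ is a tower satisfying 2 for $n-1$.

Let $T\rightarrow C^*$ be an adapted cover, which exists by Lemma \ref{LemmaCover}. Then $T$ dominates
$V$. The preimage of $Z$ lies in the preimage of the boundary of $C^*$, which is a SNC divisor. Consider
the sequence of nonsingular models
$$
T\rightarrow P\rightarrow B\times\PP^1\rightarrow B\times\PP^1\rightarrow Q(x_1,\ldots,x_n).
$$
The first arrow is finite, and the second is a product of blow ups of nonsingular centers of codimension
two. The last arrow is the product with $\PP^1$ of the tower for $B$. The third arrow is finite, and we
combine it with the finite morphism at the top of that tower. Thus 2 holds.
\end{proof}

\noindent{\bf Proof of Theorem \ref{TheoremB}.} We may replace $V$ with its normalization, and regard it
as a model of an algebraic closure $\Omega$ of $\kk(V)$. The symmetric power map
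$(\PP^1)^n\rightarrow\PP^n$ is finite, and it realizes $(\PP^1)^n$ as a model $Q(x_1,\ldots,x_n)$ of
$\Omega$. We apply Theorem \ref{TheoremTower}, and combine the symmetric power map with the finite
morphism at the bottom of the tower. \qed

\vskip .1truein
\noindent{\bf Proof of Corollary \ref{CorC}.} If $X=\PP^n$, we apply Theorem \ref{TheoremB} to the blow
up $V$ of $\mathcal I$, with $Z$ the zero locus of $\mathcal I\OO_V$.

In general, choose a neighborhood $U$ of the given point with an \'etale morphism $U\rightarrow\PP^n$.
Then $U$ is an open subset of the normalization $\overline X$ of $\PP^n$ in $\kk(X)$. Extend
$\mathcal I|U$ to $\overline X$, let $V$ be the blow up of the extension, and let $Z\subset V$ be its
zero locus. Let $T_l\rightarrow\cdots\rightarrow T_0=\PP^n$ be the tower of Theorem \ref{TheoremB}, and
let $T\subset T_l$ be the preimage of $U$ under $T_l\rightarrow V\rightarrow\overline X$. Then
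$\mathcal I\OO_T$ has the required form.

The schemes $T_i\times_{\PP^n}U$ are nonsingular, and the morphisms between them are finite and flat, or
are blow ups of nonsingular centers. The morphism $T\rightarrow T_l\times_{\PP^n}U$ is an open immersion,
since it is a section over $T$ of an \'etale morphism. It is closed, since $T$ is proper over $U$. Thus
$T$ is a connected component, and the components of the $T_i\times_{\PP^n}U$ which lie under $T$ form a
tower over $U$. \qed

\section{Factorization}\label{SecFact}

\begin{Theorem}\label{TheoremExchange}
Suppose that $\Omega$ is algebraically closed, and that $b_1,\ldots,b_{n-1},x$ and
$b_1,\ldots,b_{n-1},y$ are transcendence bases of $\Omega$ over $\kk$. Write $b=(b_1,\ldots,b_{n-1})$.
Then there exists a diagram of nonsingular models of $\Omega$
$$
Q(b,x)\leftarrow T_1\rightarrow V\leftarrow T_2\rightarrow W\leftarrow T_3\rightarrow V'
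\leftarrow T_4\rightarrow Q(b,y)
$$
in which every arrow is a tower.
\end{Theorem}

\begin{proof}
Let $F$ be the algebraic closure of $\kk(b)$ in $\Omega$, and let $L=F(x,y)$. We apply Theorem
\ref{TheoremKey} to $x$ and the model $Q(b,x)$, and also to $y$ and the model $Q(b,y)$, with $Z$ empty
in both cases. We obtain two families $C$ and $C'$ for $L$. The conclusions of Theorem \ref{TheoremKey}
for each of them, and of Theorem \ref{TheoremCompare} for the pair, hold eventually. By Theorem
\ref{TheoremTower}, they all hold for a base $(B,\Delta)$ such that $B\rightarrow Q(b)$ is a tower.
(If $n=1$, then $B$ is a point.)

Let $C^*\rightarrow P$ be as in Theorem \ref{TheoremKey} for $x$. Then $P\rightarrow Q(b,x)$ is a
tower. Let $T_0$ be an adapted cover of $C^*$. It is nonsingular and finite over $P$, so
$T_0\rightarrow Q(b,x)$ is a tower. By (T1), a sequence of star subdivisions transforms $C^*$ into a
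nonsingular toroidal modification $V$ of $C_B$. By Lemma \ref{LemmaLift}, there is a tower
$T_1\rightarrow T_0$ such that $T_1$ is finite over $V$. This gives the first two arrows.

The same construction for $y$ gives a nonsingular toroidal modification $V'$ of $C'_B$ and the last two
arrows. The four arrows in the middle are provided by Theorem \ref{TheoremCompare}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{TheoremA}.} Both $X$ and $Y$ are models of $\Omega$. By projective
Noether normalization there are finite morphisms $X\rightarrow\Pi$ and $Y\rightarrow\Pi'$, where $\Pi$
and $\Pi'$ are models isomorphic to $\PP^n$. The symmetric power map gives transcendence bases
$x_1,\ldots,x_n$ and $y_1,\ldots,y_n$ of $\Omega$, with finite morphisms
$$
Q(x_1,\ldots,x_n)\rightarrow\Pi,\qquad Q(y_1,\ldots,y_n)\rightarrow\Pi'.
$$
By the exchange lemma, we can reorder the $x_j$ so that $y_1,\ldots,y_i,x_{i+1},\ldots,x_n$ is a
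transcendence basis for $0\le i\le n$. Let $Q_i$ be the corresponding model $(\PP^1)^n$.

Theorem \ref{TheoremExchange} connects $Q_{i-1}$ to $Q_i$ by a diagram with four varieties in its top
row. We join these $n$ diagrams, and compose the two outermost towers with $Q_0\rightarrow\Pi$ and
$Q_n\rightarrow\Pi'$. This connects $\Pi$ to $\Pi'$, with $4n$ varieties in the top row. Finally, we attach
$X\stackrel{=}{\leftarrow}X\rightarrow\Pi$ on the left and
$\Pi'\leftarrow Y\stackrel{=}{\rightarrow}Y$ on the right. The result is the required diagram, with
$m=4n+2$. \qed

\begin{thebibliography}{KKMS}

\bibitem[Ab]{Ab} S. Abhyankar, {\it Resolution of singularities of embedded algebraic surfaces},
second edition, Springer, 1998.

\bibitem[AdJ]{AdJ} D. Abramovich and A. J. de Jong, {\it Smoothness, semistability, and toroidal
geometry}, J. Algebraic Geom. 6 (1997), 789--801.

\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W{\l}odarczyk, {\it Torification and
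factorization of birational maps}, J. Amer. Math. Soc. 15 (2002), 531--572.

\bibitem[AP]{AP} K. Adiprasito and I. Pak, {\it All triangulations have a common stellar subdivision},
arXiv:2404.05930.

\bibitem[BP]{BP} F. Bogomolov and T. Pantev, {\it Weak Hironaka theorem}, Math. Res. Lett. 3 (1996),
299--307.

\bibitem[CP]{CP} V. Cossart and O. Piltant, {\it Resolution of singularities of threefolds in positive
characteristic I}, J. Algebra 320 (2008), 1051--1082.

\bibitem[C1]{C1} S. D. Cutkosky, {\it Toroidalization of birational morphisms of 3-folds},
arXiv:math/0407258.

\bibitem[C2]{C2} S. D. Cutkosky, {\it Toroidalization of dominant morphisms of 3-folds}, Mem. Amer.
Math. Soc. 190 (2007), no. 890.

\bibitem[C3]{C3} S. D. Cutkosky, {\it Counterexamples to local monomialization in positive
characteristic}, Math. Ann. 362 (2015), 321--334.

\bibitem[D]{D} V. Danilov, {\it The decomposition of certain birational morphisms}, Math. USSR Izv. 16
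(1981), 419--429.

\bibitem[DP]{DP} C. De Concini and C. Procesi, {\it Complete symmetric varieties II}, Adv. Stud. Pure
Math. 6 (1985), 481--513.

\bibitem[DM]{DM} P. Deligne and D. Mumford, {\it The irreducibility of the space of curves of given
genus}, Publ. Math. IH\'ES 36 (1969), 75--109.

\bibitem[H]{H} H. Hironaka, {\it Resolution of singularities of an algebraic variety over a field of
characteristic zero}, Ann. of Math. 79 (1964), 109--326.

\bibitem[dJ1]{dJ1} A. J. de Jong, {\it Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES
83 (1996), 51--93.

\bibitem[dJ2]{dJ2} A. J. de Jong, {\it Families of curves and alterations}, Ann. Inst. Fourier 47
(1997), 599--621.

\bibitem[Ka]{Ka} Y. Kawamata, {\it Characterization of abelian varieties}, Compositio Math. 43 (1981),
253--276.

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, {\it Toroidal embeddings I},
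Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Kn]{Kn} F. Knudsen, {\it The projectivity of the moduli space of stable curves II}, Math.
Scand. 52 (1983), 161--199.

\bibitem[KV]{KV} A. Kresch and A. Vistoli, {\it On coverings of Deligne--Mumford stacks and
surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004), 188--192.

\bibitem[L]{L} Q. Liu, {\it Stable reduction of finite covers of curves}, Compositio Math. 142 (2006),
101--118.

\bibitem[T]{T} M. Temkin, {\it Stable modification of relative curves}, J. Algebraic Geom. 19 (2010),
603--677.

\bibitem[TZ]{TZ} Y. Tschinkel and Z. Zhang, {\it Oda's conjecture in dimension 3}, arXiv:2612.15257.

\bibitem[W]{W} J. W{\l}odarczyk, {\it Toroidal varieties and the weak factorization theorem}, Invent.
Math. 154 (2003), 223--331.

\end{thebibliography}

\end{document}
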